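\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\F}{{\rm F}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[lem]{Definition}
\newtheorem{remark}[lem]{Remark}
\numberwithin{equation}{section}

\title[The KPZ lower bound in planar first-passage percolation]
{The KPZ lower bound for shape fluctuations in planar first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the shape fluctuation exponent of first-passage percolation on $\Z^2$ is at least $1/3$, the value predicted by Kardar, Parisi and Zhang. This holds for every continuous distribution with an exponential moment, with no assumption on the limit shape. If the limit shape is not a polygon, we also prove that $\Var T(0,x)\ge |x|^{2/3-\e}$ outside a set of points $x$ of density zero.
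\end{abstract}

\maketitle

\section{Introduction}
Attach to the nearest-neighbor edges $e$ of $\Z^2$ independent non-negative weights $\tau_e$ with a common distribution $F$. The passage time $T(\pi)$ of a path $\pi$ is the sum of the weights of its edges. For $v,w\in\R^2$, put
$$T(v,w)=\inf_{\pi:[v]\to[w]}T(\pi),$$
where $[\,\cdot\,]$ is the coordinatewise integer part. A self-avoiding path attaining the infimum is called a \emph{geodesic}.

Let $F^-$ be the infimum of the support of $F$. Throughout the paper we assume that
\begin{equation}\label{ass}
\P(\tau_e=F^-)<\tfrac12\qquad\text{and}\qquad \E e^{\alpha\tau_e}<\infty\ \text{ for some }\alpha>0.
\end{equation}
The first condition holds for every continuous $F$. Under \eqref{ass}, almost surely balls for $T$ are bounded and geodesics exist. The time constant $g(x)=\lim_{t\to\infty}t^{-1}T(0,tx)$ is a deterministic norm with the symmetries of the lattice \cite{Kes86,ADH}.

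\subsection{Background and related works}
Write $B(t)=\{x\in\R^2\mid T(0,x)\le t\}$ and $\B=\{x\in\R^2\mid g(x)\le1\}$. By the shape theorem of Cox and Durrett \cite{CD}, $t^{-1}B(t)$ converges to $\B$. The theory of Kardar, Parisi and Zhang \cite{KPZ} predicts that $B(t)$ deviates from $t\B$ by $t^{1/3+o(1)}$, and that $\Var T(0,x)$ has order $|x|^{2/3}$. This scale has been confirmed in exactly solvable directed models, for instance by Johansson \cite{Joh}. For first-passage percolation, the estimates of Kesten \cite{Kes93} and Alexander \cite{Alex} bound the deviation above by $t^{1/2+o(1)}$. See \cite{BSS,ABR} for recent power improvements in rotationally invariant models.

The known lower bounds are far from the prediction. Pemantle and Peres \cite{PP} and Newman and Piza \cite{NP} showed that the variance is at least of order $\log|x|$. Fluctuations of order $\sqrt{\log |x|}$ for wide classes of distributions were obtained in \cite{Cha,BC,DHHX}, and for the non-random part in \cite{Has}. Building on an inequality of Wehr and Aizenman \cite{WA}, Newman and Piza also proved that the fluctuation exponent is at least $1/8$ in directions of curvature. Chatterjee \cite{Cha} obtained the exponent $1/8$ for the shape. The Wehr--Aizenman method gives only $1/5$ even if the scaling relation between the fluctuation and wandering exponents is granted.

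In every dimension, Zhang \cite{Zha} (for Bernoulli weights) and Nakajima \cite{Nak} (for general weights) proved that $B(t)$ is unlikely to be within $c\log t$ of any given convex set. We measure fluctuations as they do.

\begin{Def}
For $\Gamma\subset\R^2$ and $s>0$, let $\Gamma_s^-=\{v\mid \dist(v,\Gamma^c)\ge s\}$ and $\Gamma_s^+=\{v\mid\dist(v,\Gamma)\le s\}$. For $A,L\subset\R^2$, set
$$\F_L(A,\Gamma)=\inf\{s>0\mid \Gamma^-_s\cap L\subset A\cap L\subset\Gamma_s^+\}.$$
We drop $L$ when $L=\R^2$. For a unit vector $\theta$ and $\beta>0$, let $L(\theta,\beta)$ be the cone $\{av\mid a\ge0,\ |v-\theta|\le\beta\}$.
\end{Def}

\subsection{Main results}
The first theorem replaces $\log t$ by the predicted power, in every cone.

\begin{thm}\label{thm:shape}
Assume \eqref{ass} and that $\B$ is not a polygon. For every unit vector $\theta$, $\beta>0$ and $\e\in(0,1/3)$, there is $C$ such that for all $t\ge1$ and all closed convex sets $\Gamma\subset\R^2$,
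$$\P\big(\F_{L(\theta,\beta)}(B(t),\Gamma)\le t^{1/3-\e}\big)\le Ct^{-\e/3}.$$
\end{thm}

For the exponent of the whole shape, no condition on $\B$ is needed.

\begin{thm}\label{thm:exp}
Assume \eqref{ass}. Then, almost surely,
$$\limsup_{t\to\infty}\frac{\log \F(B(t),t\B)}{\log t}\ge\frac13 .$$
\end{thm}

The third theorem concerns a single passage time, centered at its own mean.

\begin{thm}\label{thm:var}
Assume \eqref{ass} and that $\B$ is not a polygon. Let $\e\in(0,1/3)$. For all large $n$ and all $s\ge1$,
\begin{equation}\label{smallball}
\frac1{n^2}\sum_{x\in\Z^2:\ n\le|x|\le2n}\P\big(|T(0,x)-\E T(0,x)|\le s\big)\le n^{\e}\Big(\frac{s}{n^{1/3}}\Big)^{3/4}.
\end{equation}
For large $n$, all but at most $n^{2-\e/4}$ of the points in this sum satisfy
\begin{equation}\label{var}
\Var T(0,x)\ge|x|^{2/3-\e}.
\end{equation}
For almost every unit vector $\theta$, \eqref{var} holds at $x=[u\theta]$ for all $u\ge1$ outside a set of finite measure for $du/u$.
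\end{thm}

\begin{remark}
The limit shape is expected never to be a polygon under \eqref{ass}. The recent preprint \cite{OAI} proves that $\partial\B$ is $C^1$ for every Gamma distribution. With that result, Theorems \ref{thm:shape} and \ref{thm:var} apply to exponential weights, that is, to the Eden--Richardson model. Our proofs do not use \cite{OAI}.
\end{remark}

\begin{remark}
We prove lower bounds only, and planarity is essential. The probability bound in Theorem \ref{thm:shape} is polynomial, while the one in \cite{Nak} at the logarithmic scale is stretched exponential. Theorem \ref{thm:var} does not cover a prescribed direction, such as an axis.
\end{remark}

\subsection{Notation and terminology}
\begin{itemize}
\item Norms $|\cdot|$ and distances are Euclidean. The positive constants $c,C$ may change from line to line. They depend only on $F$ and on the fixed parameters of the statement being proved.
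\item We write $T^\sigma$ for passage times in a configuration $\sigma$ of weights.
\item The \emph{displacement} of a path from $v$ to $w$ is $w-v$. Subpaths inherit the orientation of the path.
\item The dual ball is $\B^*=\{\rho\in\R^2\mid \rho\cdot v\le g(v)\text{ for all }v\}$. For $\rho\in\partial\B^*$ we fix $v_\rho$ with $\rho\cdot v_\rho=g(v_\rho)=1$.
\item Fix $\delta\in(0,1]$ with $\P(\tau_e<F^-+4\delta)<1/2$. An edge is \emph{heavy} if its weight is at least $F^-+4\delta$. Put $p_0=\P(\tau_e\le F^-+\delta)>0$. A \emph{light sample} is a variable distributed as $\tau_e$ conditioned on $\tau_e\le F^-+\delta$.
\end{itemize}

\subsection{Heuristics behind the proof}
The main step is to show that $T(0,\cdot)$, read along a line transversal to the geodesics, is at least as rough as a random walk. Among $k$ equally spaced points, roughly at most $s\sqrt k$ have passage time within $s$ of a given affine function. A convex curve of size $t$ is straight to precision $s$ over some length $\sqrt{st}$. So the boundary of $B(t)$ can follow it to precision $s$ only if $s\gtrsim(st)^{1/4}$, that is, $s\gtrsim t^{1/3}$.

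To prove roughness, let a red infection on the left compete with a blue infection on the right, as in \cite{HP}. Cut the plane along the interface. Move the red territory, with its source and its weights, to the left by a vector of length $t^{o(1)}$, and fill the gap with new weights. The colors are decided by an exploration, so the new configuration is again i.i.d. By planarity the two territories do not overlap after the move. Each infection keeps its old paths. Hence pulling the sources apart can only lower the winning time, apart from a boundary term.

The decrease is strict. If, after the move, the two sources nearly tie at a target, then one of the two geodesics enters the gap. Lowering one weight there improves the winning time by a constant and does not affect the original competition. Now suppose that passage times stay within $s$ of an affine function, and give one source a delay of order $s$. A near tie has probability of order $1/s$, so each move gains about $1/s$. The total gain cannot exceed the order $s$, so only about $s^2$ moves are possible. This is the random walk scale.

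Several ingredients come from earlier work. The lowering step is a resampling argument in the tradition of \cite{BK,Nak}. We control the directions of geodesics through boundedly many scales, following an idea of Dembin, Elboim and Peled \cite{DEP}. The idea of translating the environment of one path relative to another was suggested by the integration by parts of Gu and Quastel \cite{GQ} for the KPZ equation. To our knowledge, the coupling that opens the interface is new.

\section{Proof of Theorem \ref{thm:shape}}\label{sec:main}
In this section $n$ is large, $\ell=\lceil(\log n)^2\rceil$ and $\Lambda=[-n^2,n^2]^2\cap\Z^2$.

\begin{Def}
A configuration is \emph{typical} if the following hold:
\begin{enumerate}
\item[(T1)] $|T(v,w)-g(w-v)|\le\ell^2|w-v|^{1/2}$ for all $v,w\in\Lambda$;
\item[(T2)] every edge meeting $\Lambda$ has weight at most $\ell$;
\item[(T3)] every self-avoiding path of $\ell$ edges starting in $\Lambda$ has a heavy edge.
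\end{enumerate}
\end{Def}

\begin{lem}\label{lem:typ}
For large $n$, $\tau$ is typical with probability at least $1-n^{-20}$.
\end{lem}

\begin{proof}
For (T2), use the exponential moment. The edges that are not heavy form a subcritical percolation, whose cluster sizes have an exponential tail \cite[Theorem 6.75]{Gri}. This gives (T3). For (T1) we use the following bounds, valid for $x\in\Z^2$ with $|x|\ge2$ (\cite{Kes93,Alex}; see also \cite[Chapter 3]{ADH}):
\begin{gather*}
\P\big(|T(0,x)-\E T(0,x)|\ge u|x|^{1/2}\big)\le Ce^{-cu}\qquad(0\le u\le c|x|),\\
g(x)\le \E T(0,x)\le g(x)+C|x|^{1/2}\log|x|.
\end{gather*}
Apply them with $u=\ell$ when $|w-v|\ge\ell/c$. For closer pairs, (T1) follows from (T2). A union bound gives a total failure probability of at most $Cn^8e^{-c\ell}$.
\end{proof}

From now until the end of this section, $\B$ is not a polygon. For $\eta\in(0,1)$ and $\rho\in\partial\B^*$, define an increasing sequence of cones by
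\begin{align*}
K_0(\rho)&=\{v\ne0\mid\rho\cdot v\ge(1-\eta)g(v)\},\\
K_{i+1}(\rho)&=\bigcup\{K_0(\rho')\mid \rho'\in\partial\B^*,\ K_0(\rho')\cap K_i(\rho)\neq\emptyset\}.
\end{align*}
The assumption on $\B$ is used only in the next lemma.

\begin{lem}\label{lem:cone}
For every $m$ there is $\eta\in(0,1)$ such that $\rho\cdot v\ge\eta|v|$ for all $\rho\in\partial\B^*$ and $v\in K_m(\rho)$.
\end{lem}

\begin{proof}
Otherwise, let $\eta\to0$ and use compactness. We obtain $\rho\in\partial\B^*$ and $v_0,\dots,v_m\in\partial\B$ such that $\rho\cdot v_0=1$, $\rho\cdot v_m\le0$, and consecutive points $v_i,v_{i+1}$ lie on a common supporting line. The union $P$ of the segments $[v_i,v_{i+1}]$ is a connected subset of $\partial\B$.

The eight rays along the axes and diagonals cut $\partial\B$ into eight congruent arcs. If $P$ met two rays, it would contain one of these arcs, and $\B$ would be a polygon. So $P$ lies in an open right-angled sector $S$ bounded by two of the rays.

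Let $v_0'$ be the reflection of $v_0$ in one side of $S$. Then $\rho\cdot(v_0-v_0')\ge0$, and $v_0-v_0'$ points along the other side. Thus $\rho$ is non-negative on both sides of $S$. Being non-zero, it is positive on $S$. This contradicts $\rho\cdot v_m\le0$.
\end{proof}

Fix $\kappa\in(0,1/6)$, to be specified in each application, and put $r=n^\kappa$. Choose an integer $J$ with $\kappa(3/2)^J>2$, and take $\eta$ from Lemma \ref{lem:cone} with $m=2J$. Note that $|\rho|\ge\eta$ on $\partial\B^*$.

\begin{lem}\label{lem:dir}
Let $n$ be large. In a typical configuration, consider a geodesic whose endpoints have norm at most $n^{3/2}$ and whose displacement lies in $K_i(\rho)$. If a subpath has displacement $v'$ with $|v'|\ge r$, then $v'\in K_{i+J}(\rho)$.
\end{lem}

\begin{proof}
By (T1), the geodesic stays within distance $Cn^{3/2}$ of the origin. Extend the subpath one edge at a time, until its displacement has norm at least $|v'|^{3/2}$ or it is the whole geodesic. Let $v$ be the new displacement. Then $|v|\le|v'|^{3/2}+1$, and $v=y+v'+y'$, where $y,y'$ are the displacements of the two added pieces.

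Passage times add along a geodesic. So (T1) first gives $|y|+|v'|+|y'|\le C(|v|+\ell^4)$, whence $v\neq0$, and then
$$g(y)+g(v')+g(y')\le g(v)+C\ell^2|v'|^{3/4}.$$
Choose $\rho'\in\partial\B^*$ with $\rho'\cdot v=g(v)$. It follows that
$$g(v')-\rho'\cdot v'\le C\ell^2|v'|^{3/4}\le\eta g(v').$$
Thus $v,v'\in K_0(\rho')$. Since $r^{(3/2)^J}>n^2$, at most $J$ such extensions produce the whole geodesic.
\end{proof}

\begin{Def}
Fix $\rho\in\partial\B^*$. A path is \emph{monotone} if every subpath whose displacement $v$ has $|v|\ge r\ell$ satisfies $\rho\cdot v\ge\eta|v|$. A vector $v$ is \emph{lateral} if $|v|\ge2r\ell$ and $|\rho\cdot v|\le\eta|v|/3$. Two lateral vectors \emph{agree} if their components orthogonal to $\rho$ point the same way.
\end{Def}

\begin{lem}\label{lem:cross}
Let $\pi_1$ be a monotone path from $x$ to $p$, and $\pi_2$ a monotone path from $y$ to $q$. If $y-x$ and $p-q$ are lateral and agree, then $\pi_1$ and $\pi_2$ have a common vertex.
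\end{lem}

\begin{proof}
Extend each path by a ray in direction $-\rho$ from its first point, and by a ray in direction $\rho$ from its last point. The extended curves are in opposite orders at the two ends, so they meet.

Suppose that a point $v$ of $\pi_2$ lies on the ray from $x$. The component of a lateral vector orthogonal to $\rho$ has at least $9/10$ of its length. Hence $|v-y|\ge\frac9{10}|x-y|$, while $\rho\cdot(v-y)\le\eta|x-y|/3$. For large $n$, this contradicts monotonicity at a vertex of $\pi_2$ within distance one of $v$.

In the same way, none of the four rays meets the other path. Two of these parallel rays can meet only if one contains the starting point of the other, so a ray of $\pi_1$ cannot meet a ray of $\pi_2$. Therefore the two lattice paths themselves meet.
\end{proof}

Next we find a nearly straight piece of $\partial\Gamma$.

\begin{lem}\label{lem:flat}
Let $L=L(\theta,\beta)$ with $\beta\le1/2$. There is $C_1$ such that the following holds for large $t$, for $1\le s\le t^{1/3}$ and $w=\sqrt{st}$. Suppose that a closed convex set $\Gamma$ satisfies
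\begin{equation}\label{near}
(t-t^{2/3})\B\cap L\subset\Gamma_s^+,\qquad \Gamma_s^-\cap L\subset(t+t^{2/3})\B.
\end{equation}
Then there are $\zeta\in L(\theta,\beta/2)$ and $\rho\in\partial\B^*$ such that:
\begin{enumerate}
\item[(a)] $g(\zeta)$ and $\rho\cdot\zeta$ are within $C_1t^{2/3}$ of $t$;
\item[(b)] $\rho\cdot(v-\zeta)\le C_1s$ for all $v\in\Gamma_s^+$;
\item[(c)] if $|v-\zeta|\le w$ and $\rho\cdot(v-\zeta)\le-C_1s$, then $v\in\Gamma_s^-$.
\end{enumerate}
\end{lem}

\begin{proof}
Use coordinates $v=\xi\theta^\perp+h\theta$, and let $h=f_0(\xi)$ be the upper boundary of $t\B$. Fix a small $c>0$ such that the half-strip
$$Z=\{|\xi|\le3ct,\ h\ge t/(2g(\theta))\}$$
lies in $L(\theta,\beta/2)$, and $f_0$ is $C$-Lipschitz and at least $3t/(4g(\theta))$ on $|\xi|\le4ct$.

If the disc of radius $s$ about $v$ lies in $\Gamma_s^+$, then $v\in\Gamma$, by the separation theorem. So $\Gamma$ contains the points of $Z$ with $h\le f_0(\xi)-Ct^{2/3}$. Suppose that $\Gamma$ contained a point with $|\xi|\le2ct$ and $h=f_0(\xi)+C't^{2/3}$. It would contain the triangle spanned by this point and the base of $Z$. Moving down by $Cs$ would give a point of $\Gamma_s^-\cap L$, which violates \eqref{near} if $C'$ is large.

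Thus the upper boundary of $\Gamma$ over $|\xi|\le2ct$ is a concave function $f$ with $|f-f_0|\le Ct^{2/3}$. Its slope is bounded on $|\xi|\le ct$. In this range there is an interval of length $4w$ on which the slope varies by at most $Cw/t$. Let $\zeta$ be the point of the graph above its midpoint, and let $\rho\in\partial\B^*$ be an outer normal of $\Gamma$ at $\zeta$. Then (b) holds. Over the interval, the graph is within $Cw^2/t=Cs$ of the supporting line, which gives (c).

The bound on $g(\zeta)$ follows from the bound on $f-f_0$. For a small constant $c'>0$, the point $v=(1-c')\zeta+c'tv_\rho$ lies in $Z$ and has $g(v)\le t+Ct^{2/3}$. So it is within $Ct^{2/3}$ of $\Gamma$, and $\rho\cdot v\le\rho\cdot\zeta+Ct^{2/3}$. This gives $\rho\cdot\zeta\ge t-Ct^{2/3}$, and (a) follows.
\end{proof}

The central estimate is the following bound, which has the form of the second moment of the local time of a random walk.

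\begin{lem}\label{lem:key}
There is $C$ such that the following holds for large $n$. Let $\rho\in\partial\B^*$, $z,b\in\Z^2$ and an integer $k\ge1$ satisfy
\begin{equation}\label{hyp}
|b|\ge r^2,\qquad|\rho\cdot b|\le\frac{\eta|b|}4,\qquad z+ib\in K_0(\rho)\cap\{|v|\le n\}\quad(0\le i\le2k).
\end{equation}
For $a,\lambda\in\R$ and $s\ge2\ell$, let
$$N=\sharp\{0\le i\le k\mid |T(0,z+ib)-a-\lambda i|\le s\}.$$
Then $\E N^2\le C\ell s^2k$.
\end{lem}

Before proving Lemma \ref{lem:key}, we deduce the theorem from it.

\begin{proof}[Proof of Theorem \ref{thm:shape}]
We may assume that $t$ is large and $\beta\le1/2$. Put $L=L(\theta,\beta)$, $s=2t^{1/3-\e}$, $w=\sqrt{st}$ and $\kappa=\e/4$. Let $n=\lceil C_0t\rceil$, where $C_0$ is such that $2\B\subset\{|v|\le C_0\}$. Let $\mathcal S$ be the event that $\tau$ is typical and
$$\Gamma_s^-\cap L\subset B(t)\cap L\subset\Gamma_s^+.$$
By Lemma \ref{lem:typ} it suffices to bound $\P(\mathcal S)$. If $\mathcal S$ is non-empty, (T1) implies \eqref{near}. Take the deterministic $\zeta$ and $\rho$ of Lemma \ref{lem:flat}.

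We place a lattice progression just outside $\Gamma$, almost parallel to its boundary. By Minkowski's theorem there is $b_0\in\Z^2\setminus\{0\}$ with $|b_0|\le Cr^4$ and $|\rho\cdot b_0|\le r^{-4}$. Then $b=\lceil r^2/|b_0|\rceil b_0$ satisfies
$$r^2\le|b|\le Cr^4,\qquad|\rho\cdot b|\le2r^{-2}.$$
Set $k=\lfloor w/(4|b|)\rfloor$ and $D=s+kr^{-2}=o(w)$. Let $z=[\zeta+C_2Dv_\rho]$ and $z_i=z+ib$. If $C_2$ is a large constant, then
$$C_1s<d_i:=\rho\cdot(z_i-\zeta)\le CD\qquad(0\le i\le k).$$
The points $z_0,\dots,z_{2k}$ are within distance $w$ of $\zeta$, so \eqref{hyp} follows from (a).

We claim that on $\mathcal S$,
\begin{equation}\label{affine}
|T(0,z_i)-t-d_i|\le s':=C(s+\ell^2\sqrt D)\qquad(0\le i\le k).
\end{equation}
By (c), the vertex $[z_i-(d_i+2C_1s)v_\rho]$ lies in $\Gamma_s^-\cap L\subset B(t)$. Together with (T1), this gives the upper bound.

By (b), $z_i\notin B(t)$. Let $v$ be the last vertex in $B(t)$ of a geodesic from $0$ to $z_i$. Then $T(0,v)\ge t-\ell$ by (T2). The upper bound gives $T(v,z_i)\le CD$, and so $|z_i-v|\le CD$. Hence $v\in B(t)\cap L\subset\Gamma_s^+$, and (b) yields $g(z_i-v)\ge d_i-C_1s$. The lower bound in \eqref{affine} now follows from (T1).

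Since $d_i$ is affine in $i$, Lemma \ref{lem:key} with $s'$ in place of $s$ gives
$$\P(\mathcal S)\le\frac{C\ell (s')^2}{k}\le C\ell\Big(\frac{s^2}k+\frac{\ell^4}{r^2}\Big)\le C\ell^5t^{-\e/2},$$
where we used $k\ge ct^{2/3-3\e/2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
Write $z_i=z+ib$, and fix a delay $u\in\R$. Define
$$R^\tau(i,j)=T^\tau(-jb,z_i)-a-\lambda(i+j),\qquad M^\tau(i,j)=\min\{R^\tau(i,j),\,R^\tau(i,0)+u\}.$$
Thus $M^\tau(i,j)$ is the recentered winning time at $z_i$ for the sources $-jb$ and $0$. Let
$$\psi(y)=\min\{\max\{y+2s,0\},4s\},\qquad \Psi_j=\sum_{i=0}^k\E\,\psi(M^\tau(i,j)),$$
and consider the near ties
$$E(i,j,u)=\{|R^\tau(i,j)|\le s,\ \ |R^\tau(i,j)-R^\tau(i,0)-u|\le\delta\}.$$
In Steps 1--4 we show that, for $1\le j<k$,
\begin{equation}\label{step}
\sum_{i=0}^k\P(E(i,j+1,u))\le C\ell\,(\Psi_j-\Psi_{j+1}+6s).
\end{equation}
Fix such a $j$, and put $x=-jb$ and $x'=x-b$. Let
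$$\mathcal K=\{v\mid |v|<r\}\cup\{v\in K_J(\rho)\mid |v|\le n^{5/4}\}.$$

\smallskip\noindent\emph{Step 1: the coupling.}
Let $\tau^*$ be an independent copy of $\tau$. We construct a configuration $\sigma$ from $(\tau,\tau^*)$ while running Dijkstra's algorithm in $\sigma$. There is a red source at $x$ with starting time $-\lambda j$, and a blue source at $0$ with starting time $u$.

Each unsettled source is offered its own starting time and color. Each settled vertex $v$ offers every unsettled neighbor $v'$ the color of $v$ and the time of $v$ plus $\sigma_{\{v,v'\}}$. At each step the earliest offer is accepted, with a fixed rule for ties, and the vertex receiving it is settled with that time and color. When $v$ is settled, we define $\sigma_e$ on the edges $e$ at $v$ where it is not yet defined, in a fixed order:
$$\sigma_e=\begin{cases}
\tau_{e-b}&\text{if $v$ is red, $v-x\in\mathcal K$, and $\tau_{e-b}$ has not been read before},\\
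\tau_e&\text{if $v$ is blue, $v\in\mathcal K$, and $\tau_e$ has not been read before},\\
\tau_e^*&\text{otherwise}.
\end{cases}$$

Each variable that is read is new, and its choice depends only on the values read earlier. So the successive values are i.i.d.\ with distribution $F$. The run therefore has the same law as Dijkstra's algorithm in an i.i.d.\ configuration. In particular, every vertex is settled almost surely, and \emph{$\sigma$ has the same law as $\tau$}.

The time of $v$ is $\min\{T^\sigma(x,v)-\lambda j,\ T^\sigma(0,v)+u\}$. Following accepted offers backwards gives a $\sigma$-geodesic to $v$ from the source of its color. All vertices of this geodesic have that color, and each of its edges received its weight when its initial vertex was settled.

\smallskip\noindent\emph{Step 2: the gap.}
Define
$$A=\{x'\}\cup\{p-b\mid p\text{ is red},\ p-x\in\mathcal K\},\qquad A'=\{0\}\cup\{q\mid q\text{ is blue},\ q\in\mathcal K\}.$$
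Every edge whose $\tau$-weight is read has an endpoint in $A\cup A'$. We claim that
\begin{equation}\label{gap}
\dist(A,A')>r\qquad\text{if $\sigma$ is typical}.
\end{equation}
By \eqref{hyp}, every vector within distance $r$ of a positive integer multiple of $b$ is lateral and agrees with $b$. By Lemma \ref{lem:cone}, $\mathcal K$ contains no lateral vector. As $A\subset x'+\mathcal K$ and $A'\subset\mathcal K$, we get $\dist(x',A')>r$ and $\dist(0,A)>r$.

Now take a red $p\in x+\mathcal K$ and a blue $q\in\mathcal K$. The red geodesic from $x$ to $p$ and the blue geodesic from $0$ to $q$ are disjoint. Both are monotone. Indeed, for a displacement in $K_J(\rho)$ this follows from Lemmas \ref{lem:dir} and \ref{lem:cone}. For a displacement of norm less than $r$, (T1) bounds the diameter of the geodesic by $Cr<r\ell$. By Lemma \ref{lem:cross}, $p-q$ cannot be within distance $r$ of $b$. This proves \eqref{gap}.

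\smallskip\noindent\emph{Step 3: comparison of the winning times.}
Suppose that $\sigma$ is typical. By \eqref{gap}, the two colors never request the same $\tau$-weight. Neither color requests a weight twice. So the conditions ``has not been read before'' are always met.

Let $0\le i\le k+1$. Both $z_i$ and $z_i-x=z_{i+j}$ lie in $K_0(\rho)$ and have norm at most $n$. By Lemma \ref{lem:dir} and (T1), the colored geodesic to $z_i$ stays in $x+\mathcal K$ if it is red, and in $\mathcal K$ if it is blue. All its weights were therefore copied from $\tau$, and we obtain
\begin{align*}
z_i\text{ red}&\ \Longrightarrow\ R^\tau(i-1,j+1)\le R^\sigma(i,j)=M^\sigma(i,j),\\
z_i\text{ blue}&\ \Longrightarrow\ R^\tau(i,0)+u\le R^\sigma(i,0)+u=M^\sigma(i,j).
\end{align*}
By \eqref{gap}, it is impossible that $z_i$ is blue and $z_{i+1}$ is red. So among $z_0,\dots,z_{k+1}$ the red points come first. For $0\le i\le k$, define
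$$W(i)=\begin{cases}
M^\sigma(i+1,j)&\text{if $z_{i+1}$ is red},\\
M^\sigma(i,j)&\text{if $z_i$ is blue},\\
+\infty&\text{otherwise}.
\end{cases}$$
With at most one exception, the $W(i)$ are different terms of the list $M^\sigma(0,j),\dots,M^\sigma(k,j)$. Thus, with $\psi(+\infty)=4s$,
\begin{equation}\label{dom}
M^\tau(i,j+1)\le W(i),\qquad\sum_{i=0}^k\psi(W(i))\le\sum_{i=0}^k\psi(M^\sigma(i,j))+4s .
\end{equation}

Let $G_i$ be the event that $\sigma$ is typical and
$$-2s\le M^\tau(i,j+1)\le s,\qquad M^\tau(i,j+1)\le W(i)-\delta.$$
On $G_i$ we have $\psi(W(i))-\psi(M^\tau(i,j+1))\ge\delta$. Take expectations in \eqref{dom}, using that $\sigma$ has the law of $\tau$. Atypical $\sigma$ contribute at most $4s(k+1)n^{-20}\le s$. Hence
\begin{equation}\label{gain}
\delta\sum_{i=0}^k\P(G_i)\le\Psi_j-\Psi_{j+1}+5s.
\end{equation}

\smallskip\noindent\emph{Step 4: a near tie produces a gain.}
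We prove that, for $0\le i\le k$,
\begin{equation}\label{tie}
\P(E(i,j+1,u))\le\frac{16\ell}{p_0}\,\P(G_i)+2n^{-20}.
\end{equation}
Together with \eqref{gain}, this gives \eqref{step}.

Consider self-avoiding paths $\pi$ to $z_i$ from $x'$ or from $0$. Define the \emph{cost} of $\pi$ to be $T^\tau(\pi)-a-\lambda(i+j+1)$ in the first case, and $T^\tau(\pi)-a-\lambda i+u$ in the second. The minimal cost is $M:=M^\tau(i,j+1)$. Let $\pi_{\min}(\tau)$ be a path attaining it, chosen by a fixed rule. Call $\pi$ a \emph{candidate} if its cost is at most $M+\delta$. To control the multiplicity of the resampling, we put
$$h(e)=2^{\min\{\dist(e,A\cup A')/\ell,\ \ell\}},\qquad H(\pi)=\sum_{e\in\pi}h(e),$$
where an edge is identified with its pair of endpoints.

Let $E^*$ be the event that $E(i,j+1,u)$ occurs and both $\tau$ and $\sigma$ are typical. We work on $E^*$. A candidate has passage time at most $Cn$, so by (T3) it has fewer than $n^{3/2}$ edges.

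The $\tau$-geodesics from $x'$ to $z_i$ and from $0$ to $z_i$ are candidates, because of the near tie. Together they connect $A$ to $A'$. By \eqref{gap}, one of them has an edge at distance at least $r/2-2\ge\ell^2$ from $A\cup A'$. Let $\pi$ be a candidate maximizing $H$. Then $H(\pi)\ge2^\ell$. Since $\pi$ starts in $A\cup A'$, it has at least $\ell$ edges.

Cut $\pi$ into blocks having between $\ell$ and $2\ell$ edges. On each block, $h$ varies by a factor at most $4$, and each block has a $\tau$-heavy edge by (T3). So the heavy edges contribute at least $H(\pi)/(8\ell)$ to $H(\pi)$. The edges whose $\tau$-weights were read have $h=1$, and contribute at most $n^{3/2}\le2^\ell/(16\ell)$. Hence the set $S$ of heavy edges of $\pi$ whose $\tau$-weights were never read satisfies
\begin{equation}\label{mass}
\sum_{e\in S}\frac{h(e)}{H(\pi)}\ge\frac1{16\ell}.
\end{equation}

For any edge $e$, let $\tau^{(e)}$ be $\tau$ with $\tau_e$ replaced by an independent light sample. Suppose that $e\in S$. Since $\tau_e$ was never read, the construction applied to $(\tau^{(e)},\tau^*)$ gives the same $\sigma$, $W$ and $h$. The weight of $e$ has dropped by at least $3\delta$ and, by (T2), by at most $\ell$. So the new minimal cost lies in $[M-\ell,M-2\delta]$. We also have $-s-\delta\le M\le s$ and $M\le W(i)$. Therefore $(\tau^{(e)},\tau^*)\in G_i$.

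The path $\pi'=\pi_{\min}(\tau^{(e)})$ contains $e$, because the minimal cost has decreased. The costs of $\pi'$ and $\pi$ have thus dropped by the same amount. Hence the original cost of $\pi'$ was at most that of $\pi$. So $\pi'$ was a candidate, and $H(\pi')\le H(\pi)$.

Now define
$$\Theta_e(\tau,\tau^*)=\mathbf 1_{G_i}\,\mathbf 1_{\{e\in\pi_{\min}(\tau)\}}\,\frac{h(e)}{H(\pi_{\min}(\tau))},\qquad\text{so that}\qquad\sum_e\Theta_e=\mathbf 1_{G_i}.$$
We have shown that $\Theta_e(\tau^{(e)},\tau^*)\ge h(e)/H(\pi)$ for $e\in S$, on $E^*$. By \eqref{mass},
$$\mathbf 1_{E^*}\le16\ell\sum_e\Theta_e(\tau^{(e)},\tau^*).$$
For each fixed $e$, the law of $(\tau^{(e)},\tau^*)$ has density at most $1/p_0$ with respect to that of $(\tau,\tau^*)$. Taking expectations gives $\P(E^*)\le16\ell\,\P(G_i)/p_0$, and \eqref{tie} follows.

\smallskip\noindent\emph{Step 5: summation.}
Since $0\le\Psi_j\le4s(k+1)$, summing \eqref{step} over $j$ gives, for every $u$,
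$$\sum_{j=2}^k\sum_{i=0}^k\P(E(i,j,u))\le C\ell sk.$$
If $|R^\tau(i,j)|\le s$ and $|R^\tau(i,0)|\le s$, then $E(i,j,u)$ occurs for all $u$ in a subinterval of $[-3s,3s]$ of length $2\delta$. Integrate over $u\in[-3s,3s]$, and bound the terms $j=0,1$ trivially. This yields
\begin{equation}\label{pairs}
\sum_{j=0}^k\sum_{i=0}^k\P\big(|R^\tau(i,j)|\le s,\ |R^\tau(i,0)|\le s\big)\le C\ell s^2k.
\end{equation}
Put $X_i=T(0,z_i)-a-\lambda i$. The lattice symmetry $v\mapsto z_i-v$ shows that $(R^\tau(i,j),R^\tau(i,0))$ has the same law as $(X_{i+j},X_i)$. So $\E N^2$ is at most twice the left side of \eqref{pairs}.
\end{proof}

\section{Proof of Theorem \ref{thm:exp}}
Fix $\gamma\in(0,1/3)$. It suffices to show that the event
\begin{equation}\label{eventually}
\{\F(B(t),t\B)\le t^\gamma\text{ for all large }t\}
\end{equation}
has probability zero. If $\B$ is not a polygon, this follows from Theorem \ref{thm:shape}.

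Suppose that $\B$ is a polygon and that \eqref{eventually} has positive probability. In the direction of a corner, geodesics are so confined that the method of \cite{WA,NP} already reaches $1/3$. We use it in the perturbative form of \cite{Cha,BC}.

On the event \eqref{eventually}, the variable
$$Y_0=\sup_{v\in\Z^2\setminus\{0\}}\frac{|T(0,v)-g(v)|}{|v|^\gamma}$$
is finite. Its finiteness is unaffected by changing finitely many weights. By Kolmogorov's zero--one law there is $C_3$ with $\P(Y_0\le C_3)\ge0.99$. Let $Y_x$ be the corresponding variable centered at $x$.

Let $\theta$ be a vertex of $\B$, and take distinct $\rho_+,\rho_-\in\B^*$ with $\rho_\pm\cdot\theta=1$. For $x=[n\theta]$ and every $v$,
\begin{equation}\label{corner}
g(v)+g(x-v)\ge g(x)+|(\rho_+-\rho_-)\cdot v|-C.
\end{equation}
For large $n$, with probability at least $0.97$, $\tau$ is typical and $Y_0,Y_x\le C_3$. On this event, every vertex $v$ of a geodesic from $0$ to $x$ satisfies $|v|\le Cn$ and $g(v)+g(x-v)\le g(x)+Cn^\gamma$. By \eqref{corner}, the geodesic lies in a deterministic rectangle with $m\le Cn^{1+\gamma}$ edges. By (T3), it has at least $cn/\ell$ heavy edges.

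Mark each edge of the rectangle independently with probability $p=c_0m^{-1/2}$. On each marked edge, replace $\tau_e$ by its minimum with an independent light sample, and call the result $\tau'$. The law of this minimum has a density $f\le1+1/p_0$ with respect to $F$. So the density of the law of $\tau'$ with respect to that of $\tau$ has second moment
$$\Big(1+p^2\int(f-1)^2\,dF\Big)^m\le e^{c_0^2/p_0^2}.$$
Choose $c_0$ so small that the total variation distance is at most $0.01$. Then
$$\P\big(T^{\tau'}(0,x)\ge g(x)-Cn^\gamma\big)\ge0.98.$$

On the other hand, each marked heavy edge loses at least $3\delta$. Given $\tau$ in the event above, the number of such edges on a fixed geodesic is binomial, with mean at least $cn^{(1-\gamma)/2}/\ell$. For large $n$, therefore,
$$\P\big(T^{\tau'}(0,x)\le g(x)+Cn^\gamma-cn^{(1-\gamma)/2}/\ell\big)\ge0.9.$$
Since $(1-\gamma)/2>\gamma$, the last two displays are incompatible.\qed

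\section{Proof of Theorem \ref{thm:var}}
We may assume that $s\le n^{1/3}$, since otherwise \eqref{smallball} is trivial for large $n$. We use Section \ref{sec:main} with $3n$ in place of $n$ and with $\kappa=\e/5$.

Cover the annulus by a bounded number of discs of radius $c_1n$ centered in it. Consider one such disc, with center $x_0$, and choose $\rho\in\partial\B^*$ with $\rho\cdot x_0=g(x_0)$. If $c_1$ is small, the concentric disc of radius $2c_1n$ lies in $K_0(\rho)\cap\{|v|\le3n\}$. Choose $b\in\Z^2$ with $r^2\le|b|\le3r^2$ and $|\rho\cdot b|\le C$. The lattice points of the smaller disc split into at most $Cn|b|$ progressions of step $b$, each with at most $Cn/|b|$ terms.

Fix one progression $z_i=z+ib$, and put $\phi(i)=\E T(0,z_i)$. We first show that $\phi$ is almost convex, by the path-crossing argument of \cite{AW}. In a typical configuration, geodesics from $-b$ to $z_i$ and from $0$ to $z_{i-1}$ are monotone, by Lemmas \ref{lem:dir} and \ref{lem:cone}. They meet by Lemma \ref{lem:cross}. Exchanging their final parts gives
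$$T(-b,z_{i-1})+T(0,z_i)\le T(-b,z_i)+T(0,z_{i-1}).$$
These passage times have second moments at most $Cn^2$. By translation invariance, Lemma \ref{lem:typ} and the Cauchy--Schwarz inequality,
$$2\phi(i)\le\phi(i+1)+\phi(i-1)+n^{-8}.$$
Thus $\tilde\phi(i)=\phi(i)+n^{-8}i^2$ is convex along the progression and within $1$ of $\phi$. By the triangle inequality, its increments are at most $C|b|$ in absolute value.

Let $k=\lceil\sqrt{ns}\,\rceil$, so that $k|b|=o(n)$. Cut the progression into consecutive blocks $I$ of $k$ terms, the last one possibly shorter. There are at most $Cn/(k|b|)$ blocks. Let $\Delta_I$ be the oscillation of the increments of $\tilde\phi$ within $I$. By convexity, $\sum_I\Delta_I\le C|b|$. On $I$, the function $\phi$ is within $1+k\Delta_I$ of an affine function. Condition \eqref{hyp} holds with the first point of $I$ as base point. So Lemma \ref{lem:key} and the bound $\E N\le(\E N^2)^{1/2}$ give
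$$\sum_{i\in I}\P\big(|T(0,z_i)-\phi(i)|\le s\big)\le C\sqrt{\ell k}\,(s+2\ell+k\Delta_I).$$
Sum over blocks, progressions and discs. The left side of \eqref{smallball} is at most
$$\frac{C|b|}{n}\sqrt{\ell k}\,\Big(\frac{n\ell s}{k|b|}+k|b|\Big)\le C\ell^{3/2}r^4\,\frac{s^{3/4}}{n^{1/4}}.$$
Since $r^4=(3n)^{4\e/5}$, this proves \eqref{smallball}.

Let $\mathcal X$ be the set of $x\in\Z^2\setminus\{0\}$ violating \eqref{var}. Take $s=2(2n)^{1/3-\e/2}$. By Chebyshev's inequality, each $x\in\mathcal X$ in the annulus contributes at least $3/4$ to the sum in \eqref{smallball}. Using \eqref{smallball} with $\e/16$ in place of $\e$, we get
$$\sharp\{x\in\mathcal X\mid n\le|x|\le2n\}\le Cn^{2+\e/16-3\e/8}\le n^{2-\e/4}$$
for large $n$. It follows that $\sum_{x\in\mathcal X}|x|^{-2}<\infty$. In polar coordinates this gives
$$\int_{|\theta|=1}\int_1^\infty\mathbf 1_{\{[u\theta]\in\mathcal X\}}\,\frac{du}u\,d\theta<\infty,$$
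so the inner integral is finite for almost every $\theta$.\qed

\end{document}
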